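\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[prop]{Remark}

\newcommand{\ints}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{Triangulations of Projective Modules over Noncommutative Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If the projective modules over a ring form a triangulated category, then the ring is quasi-Frobenius and the third syzygy permutes its nonprojective simple modules. We prove the converse, octahedral axiom included, whenever certain square-zero extensions of division rings split. No commutativity and no ground field are assumed. The criterion is exact for local rings, for finite rings killed by the square of a prime, and for rings in which no indecomposable projective has isomorphic top and socle. We also determine the graded commutative rings that occur for each shift functor. As an application, for every odd prime $p$ we construct a triangulated category with an object $X$ such that $p$ does not annihilate the cone of $p\cdot 1_X$. This solves a problem of Schwede.
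\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Suppose that a cocomplete triangulated category has an object $S$ for which $\pi_*=[S,-]_*$ is faithful, so that a global form of Freyd's generating hypothesis holds. Hovey and Lockridge \cite{HL} observed that the category is then equivalent to the category of projective $\pi_*S$-modules. This led them to ask which rings have a triangulated category of projective modules. Their main theorem answers the question for graded commutative rings, with the shift as suspension. The rings that occur are the finite products of graded fields and of exterior algebras $k[x]/(x^2)$ with a unit of degree $3|x|+1$. We take up the question for arbitrary rings and arbitrary suspensions. Sections 2--4 contain the general theory, section 5 makes it explicit for local rings, and section 6 treats odd primes and ring spectra.

We begin with notation. The ring $R$ may be $\ints$-graded or ungraded. Modules are right modules, graded if $R$ is, and maps have degree zero. We write $\cP$ for the category of projective modules, $J$ for the radical of $R$, $JM$ for the radical of a module $M$, and $M[n]$ for the shift with $M[n]_i=M_{i-n}$. The {\em top} of $M$ is $M/JM$, and $\Omega M$ is the kernel of a projective cover.

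A suspension may be any additive autoequivalence of $\cP$. A {\em pretriangulation} satisfies all the axioms for a triangulation except possibly the octahedral axiom. Call $R$ a {\em $\Delta$-ring} if $\cP$ admits a triangulation with some suspension. As in \cite{HL}, call it a {\em $\Delta^n$-ring} if the suspension can be taken to be $(-)[n]$. We say that $R$ is {\em twisted $3$-periodic} if it is quasi-Frobenius and $\Omega^3S$ is simple for every nonprojective simple module $S$. An indecomposable projective module is {\em weakly symmetric} if it is not simple and its top and socle are isomorphic. Our main result is

\begin{thm}\label{main}
Let $R$ be any ring.
\begin{enumerate}
\item If $\cP$ admits a pretriangulation, then $R$ is twisted $3$-periodic.
\item Suppose that $R$ is twisted $3$-periodic. Each weakly symmetric projective $P$ determines a square-zero ring extension $E_P\to D_P$ of the division ring $D_P=\End(P/JP)$. If all of these extensions split, then $R$ is a $\Delta$-ring.
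\end{enumerate}
\end{thm}

Part (1) is due to Heller \cite{heller}; the new statement is (2). The rings $E_P$ are defined in section 4, and `split' means that there is a section which is a ring map. For $R=\ints/p^2$ the extension splits exactly when $p=2$. The criterion is necessary as well as sufficient in the following generality.

\begin{thm}\label{exact}
Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $R$ has no weakly symmetric projective module;
\item[(b)] $R$ is an algebra over a field $k$, and $\End(S)$ is a separable $k$-algebra for every simple module $S$;
\item[(c)] $R$ is finite and $p^2R=0$ for some prime $p$;
\item[(d)] $J^2=0$, or $R$ is local, or $R$ is graded commutative.
\end{enumerate}
Then $R$ is a $\Delta$-ring if and only if $\cP$ admits a pretriangulation, if and only if $R$ is twisted $3$-periodic and every $E_P$ splits. In cases {\rm (a)} and {\rm (b)} the splitting is automatic.
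\end{thm}

For local rings we can also prescribe the suspension. If $R$ is graded local, $J^2=0$, and $J=xR=Rx$ for a homogeneous $x\neq 0$, then the rule $xa=\theta(a)x$ defines an automorphism $\theta$ of the graded division ring $D=R/J$.

\begin{thm}\label{local}
A graded local ring $R$ is a $\Delta^1$-ring if and only if either $J=0$, or $J^2=0$, $J=xR=Rx$ for a homogeneous $x\ne 0$, and $D$ has a unit $v$ of degree $3|x|+1$ such that
\[ \theta(v)=(-1)^{|v|}v \qquad\text{and}\qquad \theta^3(a)=(-1)^{|a|}vav^{-1}\]
for all homogeneous $a\in D$.
\end{thm}

Proposition \ref{family} gives the corresponding statement for every shift. In the commutative case it yields

\begin{thm}\label{comm}
Let $n$ be any integer. A graded commutative ring is a $\Delta^n$-ring if and only if it is a finite product of graded fields and of graded local rings of length two, with maximal ideal $(x)$, such that
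\begin{enumerate}
\item the group $U\subseteq\ints$ of degrees of homogeneous units contains $3|x|+n$, and
\item either the residue characteristic is $2$, or $|x|$ has even or infinite order in $\ints/U$.
\end{enumerate}
\end{thm}

For $n=1$, (2) follows from (1), and we recover the main theorem of \cite{HL}. The case in which $n$ and $|x|$ are even and $2$ is invertible is left open in \cite[2.7]{HL} for $n\neq0$.

Write $X/p$ for a cone of $p\cdot 1_X$. When $p$ is odd, $X/p$ is killed by $p$ in every algebraic or topological triangulated category \cite[Propositions 1 and 5]{schwede}. Schwede asked whether this holds in every triangulated category \cite[Open problem 6]{schwede}. It does not.

\begin{thm}\label{odd}
For every odd prime $p$ there is a $\Delta$-ring of order $p^{28}$ with a finitely generated projective module $X$ such that $p\cdot 1_{X/p}\neq 0$ in every triangulation of $\cP$. No triangulation of $\cP$ is algebraic or topological.
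\end{thm}

Two noncommutative results come closest to ours. Dimitrova \cite{dimitrova} classified the ungraded local rings for which $\cP$ is triangulated with the identity suspension, extending the triangulation over $\ints/4$ of Muro, Schwede and Strickland \cite{MSS}. Hanihara \cite[1.2]{hanihara}, building on \cite{amiot} and \cite{GSS}, proved that the finitely generated projectives over a finite-dimensional algebra over a perfect field admit a triangulation if and only if the algebra is twisted $3$-periodic. Muro \cite{muro} showed that the triangulation can then be chosen to have a differential graded model. Case (b) of Theorem \ref{exact} is essentially Hanihara's theorem. These arguments over a field use bimodule resolutions and the separability of $R/J$. We use resolutions of filtered modules instead, and we must check the octahedral axiom directly, since the examples of \cite{CILLSZ} show that it is not automatic. Triangulated categories without models and with $2$ invertible are known from \cite{RVdB} and from \cite{DM1, HeLe}. Those are linear over a field, so they have $p\cdot 1_{X/p}=0$.

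Our results stop short of a classification of all rings in two respects. Outside the cases of Theorem \ref{exact}, we do not know whether the extensions $E_P$ must split for a $\Delta$-ring. Also, when the suspension is prescribed, our sufficient condition (Proposition \ref{lift}) is proved necessary only when $J^2=0$.

\section{Heller parameters}

In this section we reduce the axioms to a statement about short exact sequences. If $\cP$ has a pretriangulation, then its distinguished triangles are exact sequences of modules and $R$ is quasi-Frobenius \cite[2.1]{HL}; the proof does not use the octahedral axiom. So we assume from now on that $R$ is quasi-Frobenius. We use the standard structure theory \cite[\S\S15--16]{lam}, which applies equally to graded rings. In particular $J$ is nilpotent, projective and injective modules coincide, and each is a direct sum of indecomposables with simple top and simple socle.

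The simple projective modules belong to a semisimple factor of $R$. Every autoequivalence preserves this factor, and on it the split triangles form a triangulation for any suspension. We discard it, and {\em assume that no simple module is projective}.

Let $\cM$ be the category of modules with no nonzero projective summand. It is closed under submodules and quotients, and it contains the semisimple modules. Every module is the sum of an object of $\cM$ and a projective. If $M\in\cM$ and $P$ is projective, then every map $M\to P$ lands in $JP$ and every map $P\to M$ kills $\soc P$. Hence a map $M\to N$ in $\cM$ that factors through a projective lands in $JN$. It follows that a stable isomorphism between objects of $\cM$ is an isomorphism, and that stably equal maps between semisimple modules are equal.

By a {\em resolution} of $M$ we mean an exact sequence
\[ 0\to M\to I^0\to I^1\to I^2\to N\to 0\]
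with each $I^k$ injective, and we call $N$ its {\em end}. Its class in $\Ext^3(N,M)$ is {\em invertible}, meaning that it corresponds to a stable isomorphism $N\to\Omega^{-3}M$. We write Yoneda products as compositions. A {\em resolution of a short exact sequence} $E\colon 0\to A\to B\to C\to 0$ is a short exact sequence of resolutions of $A$, $B$ and $C$. It ends in a short exact sequence $E'$. If $d_A$ and $d_C$ are the classes of the outer resolutions, then three applications of the anticommutativity of a $3\times 3$ diagram \cite[VIII.3]{maclane} give
\begin{equation}\label{sign} d_A[E']=-[E]d_C. \end{equation}

An autoequivalence $\Sigma$ of $\cP$ extends, by taking cokernels, to an exact autoequivalence of all modules. A triangle $\Delta=(f,g,h)$, written $X\to Y\to Z\to\Sigma X$, is {\em exact} if it is exact at $Y$ and $Z$ and the image of $h$ is $\ker\Sigma f$. It is then a resolution of $M=\ker f$ with end $\Sigma M$, so it has a class $[\Delta]\in\Ext^3(\Sigma M,M)$. Let $\Delta^+=(g,h,-\Sigma f)$ be its rotation and let $E$ be the sequence $0\to\ker f\to X\to\ker g\to 0$. Splicing gives
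\begin{equation}\label{rot} [\Delta][\Sigma E]=-[E][\Delta^+]. \end{equation}

A {\em Heller parameter} for $\Sigma$ is a family of invertible classes $\delta_M\in\Ext^3(\Sigma M,M)$ with two properties. It is natural: $u\delta_M=\delta_N\Sigma u$ for $u\colon M\to N$. It also obeys the {\em sign rule} $\delta_A[\Sigma E]=-[E]\delta_C$ for every $E\colon 0\to A\to B\to C\to 0$ with $B$ projective. The next result is Heller's \cite[16.4]{heller}. We include the proof to fix conventions.

\begin{prop}\label{hellerprop}
A pretriangulation of $\cP$ determines a Heller parameter for its suspension. Conversely, if $\delta$ is a Heller parameter, then the exact triangles $\Delta=(f,g,h)$ with $[\Delta]=\delta_{\ker f}$ form a pretriangulation.
\end{prop}
\begin{proof}
Every module $M$ is the kernel of a map $f$ in $\cP$, and every map of modules extends to a square between such maps. In a pretriangulation the square extends to a map of triangles. So the class of a distinguished triangle on $f$ depends only on $M$ and is natural. The sign rule follows from (\ref{rot}).

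Conversely, let $\delta$ be given. The stated triangles are closed under isomorphism and include $X\xrightarrow{1}X\to0\to\Sigma X$. The classes $[E]$ and $[\Sigma E]$ in (\ref{rot}) are isomorphisms in the stable category, so $\Delta$ is distinguished if and only if $\Delta^+$ is. Given $f\colon X\to Y$ with kernel $M$, choose a resolution $0\to M\to X\to Y\to Z\to N\to0$. The stable isomorphism $\Sigma M\to N$ determined by $\delta_M$ is represented by an isomorphism once we add or remove projective summands common to $Z$ and $N$. This completes $f$ to a distinguished triangle.

Finally, let $(a,b)$ be a square between the first maps of distinguished triangles $(f,g,h)$ and $(f',g',h')$, inducing $u\colon M\to M'$ on kernels. By injectivity there is $c_0$ with $c_0g=g'b$. It induces $u'\colon\Sigma M\to\Sigma M'$ with $\delta_{M'}u'=u\delta_M=\delta_{M'}\Sigma u$. Thus $u'-\Sigma u$ factors through a projective, and so equals $h's$ for some $s\colon\Sigma M\to Z'$. Then $(a,b,c_0-sh)$ is a map of triangles.
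\end{proof}

If $S$ is simple, a Heller parameter gives a stable isomorphism $\Omega^3S\cong\Sigma^{-1}S$. Both modules lie in $\cM$, so they are isomorphic. This proves Theorem \ref{main} (1).

We use the following test for the octahedral axiom. Criteria of this kind, which are also necessary, were found by He and Le \cite[Theorem B]{HeLe} and by D\'iaz Cabrera and Muro \cite{DM2}.

\begin{prop}\label{tr4}
Let $\delta$ be a natural family of invertible classes in $\Ext^3(\Sigma M,M)$. Suppose that every short exact sequence $E$ has a resolution that ends in $\Sigma E$ and whose three classes are given by $\delta$. Then $\delta$ is a Heller parameter, and its pretriangulation is a triangulation.
\end{prop}
\begin{proof}
The sign rule follows from (\ref{sign}). By \cite[1.4.6]{neeman}, it suffices to complete each square to a map of triangles whose mapping cone is distinguished. After rotating twice, it is enough to show that any map $(a,b,c)\colon(f,g,h)\to(f',g',h')$ of distinguished triangles can be given a distinguished cone by changing only $a$. The cone $\Gamma$ has the three maps
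\[ \begin{pmatrix}-g&0\\ b&f'\end{pmatrix},\qquad
\begin{pmatrix}-h&0\\ c&g'\end{pmatrix},\qquad
\begin{pmatrix}-\Sigma f&0\\ \Sigma a&h'\end{pmatrix}.\]
It is an extension of the distinguished triangle $(-g,-h,-\Sigma f)$ by $(f',g',h')$. Hence it is exact, and the three triangles form a resolution $H_1$ of their sequence of kernels
\[E\colon\quad 0\to A\xrightarrow{i}B\xrightarrow{q}C\to0.\]
This resolution ends in $\Sigma E$ and has outer classes $\delta_A$ and $\delta_C$.

Let $H_2$ be the resolution of $E$ given by the hypothesis. Split sequences of injective modules are injective among short exact sequences, so the identity of $E$ extends to a map $H_1\to H_2$. It induces an endomorphism $(\alpha,\beta,\gamma)$ of $\Sigma E$. Here $\alpha$ and $\gamma$ are stably the identity, and $[\Gamma]=\delta_B\beta$.

Write $\alpha-1=rs$, a factorization through an injective, and extend $s$ to $s'$ on $\Sigma B$. Subtracting $(rs,(\Sigma i)rs',0)$ makes $\alpha=1$ and does not change the stable class of $\beta$. Dually we can make $\gamma=1$. Then $\beta=1+(\Sigma i)w(\Sigma q)$ for some $w\colon\Sigma C\to\Sigma A$, so $\beta$ is an automorphism.

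The third map of $\Gamma$ has image $\Sigma B$. Compose it with $\beta$. The result is an exact triangle of class $[\Gamma]\beta^{-1}=\delta_B$, so it is distinguished. By the form of $\beta$, only the entry $\Sigma a$ has changed, say to $\Sigma a'$. Since consecutive maps still compose to zero, $(a',b,c)$ is a map of triangles, and we have found its cone.
\end{proof}

\section{Filtered modules}

Throughout sections 3 and 4, $R$ is twisted $3$-periodic. The map $S\mapsto\Omega^3S$ is injective on isomorphism classes of simple modules. It commutes with shifts, and there are finitely many simple modules up to shift, so it is bijective. Minimal resolutions commute with direct sums. Hence $\Omega^{-3}$ is an autoequivalence of the category of semisimple modules. We want to extend it to $\cP$. Projective modules vanish in the stable category, but they survive if we remember their radical filtrations.

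A {\em filtered module} is a module $X$ with a decreasing chain of submodules $X^a$, indexed by {\em weights} $a\in\half\ints$, such that $X^a=X$ for $a\ll0$ and $X^a=0$ for $a\gg0$. Its {\em layers} are $\gr^aX=X^a/X^{a+1/2}$. Filtered modules form an exact category, in which a complex is exact if it is exact on every layer. Write $Q\langle a\rangle$ for the module $Q$ with a single layer, in weight $a$. Then
\[\Hom(Q\langle a\rangle,X)=\Hom(Q,X^a),\qquad \Hom(X,Q\langle a\rangle)=\Hom(X/X^{a+1/2},Q).\]
Thus $Q\langle a\rangle$ is projective and injective when $Q$ is. By lifting projective covers of the layers, or extending their injective hulls, we see that the category is Frobenius. Its projective objects are the finite sums of such $Q\langle a\rangle$. Call a filtered map {\em null} if it factors through one of these.

Each $X$ has a filtered resolution $0\to X\to I^0\to I^1\to I^2\to FX\to0$ that is minimal on every layer, and this is unique up to isomorphism. The construction $F$ is an autoequivalence of the category of filtered modules modulo null maps. Its inverse $F^{-1}$ is given by minimal projective resolutions. For a filtered map $u$, a {\em representative} of $Fu$ is any filtered map in that class. On underlying modules and on each layer, $F$ induces $\Omega^{-3}$ stably.

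Call $X$ {\em layered} if its layers are semisimple. The functors $F^{\pm1}$ preserve layered modules. If $u$ is a map between them, then $\gr^aFu=\Omega^{-3}\gr^au$ for every representative. So $F^{\pm1}$ preserve the property of being zero, injective or surjective on a given layer. A map of layered modules that is invertible modulo null maps is an isomorphism.

For a module $M$ and a weight $j$, let $M(j)$ be $M$ with its radical filtration started in weight $j$:
\[ M(j)^a=J^{\lceil a-j\rceil}M,\qquad\text{where } J^mM=M \text{ for } m\le0.\]
Every module map $M\to N$ is a filtered map $M(j)\to N(k)$ when $j\le k$.

\begin{prop}\label{preserve}
Let $X$ be layered.
\begin{enumerate}
\item If the underlying module of $X$ is projective, or lies in $\cM$, then the same is true of $F^{\pm1}X$.
\item If $X$ has the form $M(j)$, then $F^{\pm1}X$ has the form $N(j)$.
\end{enumerate}
\end{prop}
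\begin{proof}
We treat $F$; the argument for $F^{-1}$ is the same. The projective case of (1) holds because $F$ induces $\Omega^{-3}$ stably. Suppose that $FX$ has a nonzero projective summand $Q$, and give $Q$ the induced filtration. Then $F^{-1}Q\to X$ is injective on layers, hence injective. So $X$ has a nonzero projective summand. This proves (1).

For (2), take $j=0$ and put $Y=FX$. The layers of $Y$ are semisimple and lie in weights $0,1,2,\dots$, so $JY^a\subseteq Y^{a+1}$ for integers $a\ge0$. If this inclusion is strict, then some map from $Y^a$ to a simple module $S$ is nonzero on $Y^{a+1}$. Let $b>a$ be the largest weight for which it is nonzero on $Y^b$. It is a filtered map $Y^a\to S\langle b\rangle$, nonzero on $\gr^b$. With the induced filtrations we have $Y^a=F(X^a)$. So there is a filtered map $X^a\to S'\langle b\rangle$, with $S'$ simple, that is nonzero on $\gr^b$. This is impossible, since $X^b\subseteq JX^a$.
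\end{proof}

For a module $M$, we may therefore define the module $FM$ by $F(M(0))=(FM)(0)$. Let $d_M\in\Ext^3(FM,M)$ be the class of the underlying resolution. We resolve $M(j)$ by shifting the weights in this resolution. Then $F(M(j))=(FM)(j)$, and for $j\le k$ the identity $(FM)(j)\to(FM)(k)$ represents $F$ of the identity $M(j)\to M(k)$.

The next proposition is the key point: there are very few null maps.

\begin{prop}\label{null}
Let $M$ be any module.
\begin{enumerate}
\item Let $P$ be projective and let $u\colon M(j)\to P(k)$ be null. If $j>k-1$, then $u$ lands in $\soc P$. If $j>k$, then $u=0$.
\item Let $N$ be a filtered module whose underlying module lies in $\cM$. Suppose that some map $P_0(0)\oplus P_1(\half)\to N$, with $P_0$ and $P_1$ projective, is surjective on layers. Then every null map $M(0)\to N$ is zero.
\end{enumerate}
\end{prop}
\begin{proof}
Write $\soc^m$ for the socle series, with $\soc^m=0$ for $m\le0$. A map of projectives $Q\to P$ that lands in $JP$ kills $\soc Q$, so it takes $\soc^mQ$ into $\soc^{m-1}P$. A map $Q\to J^nP$ factors through the radical of a projective cover of $J^{n-1}P$. By induction, it takes $\soc^mQ$ into $\soc^{m-n}P$.

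For (1), we may assume that $u$ is a composite $M(j)\to Q\langle a\rangle\to P(k)$. The first map kills $J^mM$ with $m=\lfloor a-j\rfloor+1$, so it lands in $\soc^mQ$. The second lands in $J^nP$ with $n=\lceil a-k\rceil$. Hence $u$ lands in $\soc^{m-n}P$. Now $m-n\le1$ if $j>k-1$, and $m-n\le0$ if $j>k$.

In (2), the null map lifts to a null map into $P_0(0)\oplus P_1(\half)$. By (1) the lift lands in the socle, which maps to zero in $N$.
\end{proof}

Let $\cJ$ be the ideal of maps in $\cP$ that land in the radical of their target, and let $\cI\subseteq\cJ$ be the ideal of maps that land in the socle. Then $\cI\cJ=\cJ\cI=0$. Propositions \ref{preserve} and \ref{null} give three constructions.
\begin{enumerate}
\item[(i)] Let $u\colon M\to N$ with $N\in\cM$. Viewed as a map $M(0)\to N(0)$, it has a unique representative $Fu$. This gives a bijection $\Hom(M,N)\to\Hom(FM,FN)$, and $ud_M=d_NFu$.
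\item[(ii)] Let $P$ be projective. The filtered maps $M(\half)\to P(0)$ are exactly the maps $u\colon M\to JP$. For such a map $Fu$ has a unique representative, which we call $\sigma u$. This gives a bijection $\Hom(M,JP)\to\Hom(FM,JFP)$.
\item[(iii)] For $u\colon P(0)\to P'(0)$, with $P$ and $P'$ projective, the representatives of $Fu$ agree modulo $\cI$. The map $u$ lies in $\cI$ exactly when it factors through $S\langle0\rangle$ for a semisimple $S$, a condition preserved by $F^{\pm1}$. So $F$ is an autoequivalence of $\cP/\cI$.
\end{enumerate}
All three are additive and compatible with direct sums. The map $\sigma u$ also represents $F$ of $u\colon M(0)\to P(0)$. If $w\colon M'\to M$ and $v\colon P\to P'$, then uniqueness gives
\begin{equation}\label{comp} \sigma(vuw)=(Fv)(\sigma u)(Fw) \end{equation}
for any representatives $Fv$ and $Fw$ in weight $0$. In particular $\sigma$ is multiplicative on $\cJ$.

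The following exactness property will give the octahedral axiom. It is the reason for allowing half-integer weights.

\begin{prop}\label{horse}
Let $A,B,C\in\cM$ and let $P$ be projective. Every exact sequence
\[ 0\to A\xrightarrow{(i_0,\,i_1)}B\oplus P\xrightarrow{(q_0,\,q_1)}C\to0\]
has a resolution with classes $d_A$, $d_{B\oplus P}$, $d_C$ that ends in
\[ 0\to FA\xrightarrow{(Fi_0,\,\sigma i_1)}FB\oplus FP\xrightarrow{(Fq_0,\,Fq_1)}FC\to0.\]
\end{prop}
\begin{proof}
Let $B'$ be $B$ with the filtration $B(0)^a+i_0(A(\half)^a)$. It is layered. Since $i_1$ lands in $JP$, the map $(i_0,i_1)\colon A(\half)\to B'\oplus P(0)$ is filtered. Let $A'$ be $A$ with the filtration induced from $B'\oplus P(0)$.

The quotient filtration on $C$ is $C(0)$. Indeed, it contains $C(0)^a$ in weight $a$, and $q_0i_0(A(\half)^a)=q_1i_1(A(\half)^a)\subseteq q_1(P(0)^a)\subseteq C(0)^a$. So we have an exact sequence of layered modules
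\[0\to A'\to B'\oplus P(0)\to C(0)\to0.\]
Apply the horseshoe lemma to minimal resolutions of the outer terms. The sequence splits on each layer, and a horseshoe resolution of a split sequence is isomorphic to the sum of its outer resolutions. Hence the middle resolution is minimal too. We obtain a resolution of the sequence that ends in
\[0\to FA'\to FB'\oplus(FP)(0)\to(FC)(0)\to0.\]

The identity maps $A(\half)\to A'$ and $B(0)\to B'$ are filtered. Applying $F$, choose representatives $\alpha\colon FA\to FA'$ and $\beta\colon FB\to FB'$. They are stable isomorphisms between objects of $\cM$, hence isomorphisms of modules. They identify the classes of the resolutions with $d_A$ and $d_B$.

It remains to identify the four maps. Since $B'$ is a quotient, on each layer, of $B(0)\oplus A(\half)$, it satisfies the hypothesis of Proposition \ref{null} (2). So does $FB'$. The composite $FA\xrightarrow{\alpha}FA'\to FB'$ and the map $\beta Fi_0$ both represent $F$ of $i_0\colon A(0)\to B'$, so they are equal. The composite $FA\xrightarrow{\alpha}FA'\to FP$ represents $F$ of $i_1\colon A(\half)\to P(0)$, so it is $\sigma i_1$. The maps $FB\xrightarrow{\beta}FB'\to FC$ and $FP\to FC$ are $Fq_0$ and $Fq_1$, by the uniqueness in (i).
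\end{proof}

\section{Triangulations of projective modules}

We now prove Theorem \ref{main} (2) and Theorem \ref{exact}. Say that an autoequivalence $\Sigma$ of $\cP$ {\em lifts $F$} if there are isomorphisms $\Sigma P\cong FP$ under which
\[ \Sigma u\equiv Fu \pmod{\cI}\ \text{ for all } u,\qquad \Sigma u=\sigma u\ \text{ for all } u\in\cJ.\]

\begin{prop}\label{lift}
If $\Sigma$ lifts $F$, then $\cP$ admits a triangulation with suspension $\Sigma$.
\end{prop}
\begin{proof}
Identify $\Sigma P$ with $FP$, and let $M\in\cM$. For projective $P$ we have bijections
\[\Hom(\Sigma P,\Sigma M)\cong\Hom(P,M)\cong\Hom(\Sigma P,FM).\]
They are natural in $P$, because maps to $FM\in\cM$ kill socles of projectives. By the Yoneda lemma there is a unique isomorphism $\eta_M\colon\Sigma M\to FM$ such that $\eta_M\Sigma v=Fv$ for all $v\colon P\to M$.

Precomposing with $\Sigma v$ for a surjective $v$ shows that $\eta$ is natural on $\cM$. It also shows that $(\sigma u)\eta_M=\Sigma u$ for every map $u$ from $M$ to a projective, since
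\[(\sigma u)\eta_M\Sigma v=(\sigma u)(Fv)=\sigma(uv)=\Sigma(uv).\]

Put $\delta_M=d_M\eta_M$. This is a natural family of invertible classes on $\cM$, and it extends uniquely to all modules because $\Ext^3$ ignores projective summands. Let $E$ be a sequence as in Proposition \ref{horse}. The identities above show that $\eta$ identifies $\Sigma E$ with the end of the resolution constructed there, and identifies the three classes with $\delta$.

An arbitrary short exact sequence is the sum of such an $E$ and a split sequence of projectives, since projective summands of its outer terms split off. A split sequence of projectives plainly has a resolution of the required kind. Proposition \ref{tr4} completes the proof.
\end{proof}

Any such triangulation restricts to the finitely generated projectives, because a cone of a map between them is an extension of finitely generated modules.

Next we decide when a lift exists. If $P$ is an indecomposable projective, then so is $FP$, since its top is simple. Define
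\[ E_P=\frac{\{(u,u')\in\End(P)\times\End(FP)\ :\ u'\equiv Fu \bmod\cI\}}{\{(u,\sigma u)\ :\ u\in\cJ(P,P)\}}.\]
The denominator is an ideal by (\ref{comp}). Projection to the first coordinate gives a surjection $E_P\to D_P=\End(P)/\cJ(P,P)$. Its kernel is $\cI(FP,FP)$, which has square zero and vanishes unless $P$ is weakly symmetric.

\begin{prop}\label{obstruction}
Some autoequivalence lifts $F$ if and only if $E_P\to D_P$ splits for every weakly symmetric $P$.
\end{prop}
\begin{proof}
If $\Sigma$ lifts $F$, then $u\mapsto(u,\Sigma u)$ induces a section.

Conversely, choose one indecomposable projective $P$ in each isomorphism class, and a section of each $E_P\to D_P$. The preimage of the image of the section is a ring of pairs $(u,u')$ that projects bijectively to $\End(P)$. It is therefore the graph of a ring map $\End(P)\to\End(FP)$. This map agrees with $F$ modulo $\cI$ and with $\sigma$ on $\cJ(P,P)$, so it is bijective.

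Set $\Sigma P=FP$, and define $\Sigma$ on endomorphisms by this ring map. All maps between distinct chosen modules lie in $\cJ$, and on them we set $\Sigma=\sigma$. By (\ref{comp}), $\Sigma$ is a functor. It is fully faithful and reaches every indecomposable projective. Extending it by direct sums gives an autoequivalence of $\cP$, and this lifts $F$, as one checks on matrix entries.
\end{proof}

Propositions \ref{lift} and \ref{obstruction} prove Theorem \ref{main} (2). Case (a) of Theorem \ref{exact} follows at once. In case (b), $F$ and $\sigma$ are $k$-linear, so $E_P$ is a square-zero extension of $k$-algebras. It splits because $D_P$ is separable.

For the remaining cases we must compare an arbitrary suspension with $F$. Let $\delta$ be a Heller parameter for $\Sigma$. For each $M\in\cM$, choose $e_M\colon\Sigma M\to FM$ with $\delta_M=d_Me_M$. It is a stable isomorphism, hence an isomorphism. By naturality of $\delta$ and $d$, the maps $Ft$ and $e_N(\Sigma t)e_M^{-1}$ are stably equal for every $t\colon M\to N$ in $\cM$.

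\begin{prop}\label{compare}
Let $0\to K\xrightarrow{i}P\xrightarrow{q}M\to0$ be exact, with $K,M\in\cM$ and $P$ projective. Then there is an isomorphism $b\colon\Sigma P\to FP$ with $b\,\Sigma i=(\sigma i)e_K$ and $(Fq)b=e_M\Sigma q$.
\end{prop}
\begin{proof}
Call the sequence $E$, and let $E'$ be the sequence $(\sigma i,Fq)$ of Proposition \ref{horse}. The sign rule and (\ref{sign}) give
\[ d_Ke_K[\Sigma E]=-[E]d_Me_M=d_K[E']e_M.\]
Cancelling $d_K$, we see that $e_K$ and $e_M$ extend to an isomorphism $\Sigma E\to E'$.
\end{proof}

\begin{prop}\label{radsq}
Suppose that $J^2=0$. If $\Sigma$ has a Heller parameter, then $\Sigma$ lifts $F$, and so it is the suspension of a triangulation.
\end{prop}
\begin{proof}
Here $\cI=\cJ$, and $\cM$ consists of the semisimple modules. Hence $e$ is natural on $\cM$. For each projective $P$, apply Proposition \ref{compare} to $0\to JP\to P\to P/JP\to0$ to obtain $b_P\colon\Sigma P\to FP$.

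Let $u\colon P\to P'$. Then $b_{P'}(\Sigma u)b_P^{-1}$ and $Fu$ induce the same map on tops, so they agree modulo $\cI$. If $u\in\cJ$, write $u=itq$ with $t\colon P/JP\to JP'$. Then $b_{P'}(\Sigma u)b_P^{-1}=(\sigma i)(Ft)(Fq)=\sigma u$.
\end{proof}

This proves case (d) of Theorem \ref{exact} when $J^2=0$. Proposition \ref{length} below reduces the rest of (d) to this. Case (c) follows from

\begin{prop}\label{finite}
Let $R$ be finite, of characteristic a power of $p$, and let $P$ be an indecomposable projective. Then $E_P$ splits if and only if $\sigma(p\cdot1_P)=p\cdot1_{FP}$. This equation holds if $p^2R=0$ and $\cP$ admits a pretriangulation.
\end{prop}
\begin{proof}
The ring $D_P$ is a finite field, so it is separable over $\mathbb{F}_p$. Hence $E_P$ splits exactly when $p=0$ in $E_P$, and this is the stated equation.

Now suppose that $p^2R=0$ and that $\Sigma$ has a Heller parameter. The modules $FP$ and $\Sigma P$ have isomorphic tops, so they are isomorphic. If $pP=0$, both sides of the equation therefore vanish.

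Otherwise $K=pP$ and $M=P/pP$ lie in $\cM$. Since $p^2=0$, we can write $p\cdot1_P=itq$ with $t\colon M\to K$ surjective. Put $t'=e_K(\Sigma t)e_M^{-1}$. By Proposition \ref{compare} and (\ref{comp}),
\[ p\cdot1_{FP}=(\sigma i)\,t'\,(Fq),\qquad \sigma(p\cdot1_P)=(\sigma i)(Ft)(Fq).\]
The difference $Ft-t'$ factors through a projective, hence through the surjection $t'(Fq)\colon FP\to FK$. Say $Ft-t'=t'(Fq)s$, with $s\colon FM\to FP$. Then $\sigma(p\cdot1_P)-p\cdot1_{FP}=p\,s\,(Fq)$. This is zero because $p$ kills $FM\cong\Sigma M$.
\end{proof}

\begin{remark}
Let $R=\ints/p^2$, and let $E$ be the sequence $0\to\ints/p\to R\to\ints/p\to0$. We may take $d_{\ints/p}=[E]^3$, and then (\ref{sign}) gives $[E']=-[E]$. Thus $\sigma(p)=-p$, and $R$ is a $\Delta$-ring exactly when $p=2$. This recovers the example of \cite{MSS} and the exclusion of odd primes in \cite{HL}.
\end{remark}

\section{Local rings}

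We turn to Theorems \ref{local} and \ref{comm}. The first step is a count of lengths, similar to the one in \cite{dimitrova}.

\begin{prop}\label{length}
A local ring with $J\neq0$ is twisted $3$-periodic if and only if $J^2=0$ and $J=xR=Rx$ for some homogeneous $x$.
\end{prop}
\begin{proof}
Suppose that $R$ is twisted $3$-periodic, of length $\lambda\ge2$. Let
\[0\to\Omega^3S\to P_2\to P_1\to P_0\to S\to0\]
be the minimal resolution of a simple module. The modules $P_0$ and $P_2$ have rank one, since the first has simple top and the second has simple socle. If $P_1$ has rank $m$, then $(2-m)\lambda=2$, so $\lambda=2$. Thus $J$ is the socle of $R$, which is simple on both sides. Conversely, a ring of the stated form is quasi-Frobenius, and $\Omega S$ is simple.
\end{proof}

A graded commutative quasi-Frobenius ring is a finite product of local rings, so this finishes the proof of Theorem \ref{exact}. Now let $R$ be as in Proposition \ref{length}, and put $i=|x|$.

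\begin{prop}\label{family}
The ring $R$ is a $\Delta^n$-ring if and only if there are homogeneous units $w_j\in D$ $(j\in\ints)$ of degree $-3i-n$ such that
\begin{equation}\label{wj}
a\,w_j=w_{j-|a|}\,\theta^3(a)\qquad\text{and}\qquad w_{j-i}=-\theta(w_j)
\end{equation}
for all $j$ and all homogeneous units $a\in D$.
\end{prop}
\begin{proof}
By Propositions \ref{hellerprop} and \ref{radsq}, we need to describe the Heller parameters for $\Sigma=(-)[n]$. Every module is the sum of a projective and of copies of the simple modules $S_j=\soc R[j]$. So a Heller parameter is determined by its values on the $S_j$. An invertible element of $\Ext^3(\Sigma S_j,S_j)$ is the class of the triangle
\[ \Delta_j\colon\quad R[j]\xrightarrow{\ x\ }R[j-i]\xrightarrow{\ x\ }R[j-2i]\xrightarrow{\ w_jx\ }R[j+n]\]
for a unique unit $w_j\in D$ of degree $-3i-n$. Here the maps are left multiplications.

Every nonzero map $S_j\to S_{j'}$ is multiplication by a unit $a$ of degree $j-j'$. It extends to the first three terms of the triangles by lifts of $a$, $\theta(a)$ and $\theta^2(a)$. Naturality says that the last square commutes, that is, $aw_jx=w_{j'}x\theta^2(a)$. This is the first equation in (\ref{wj}).

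A short exact sequence with projective middle term is a sum of split sequences and of the sequences $0\to S_j\to R[j]\to S_{j-i}\to0$. By (\ref{rot}), the sign rule therefore says that the rotation $(x,w_jx,-x)$ of $\Delta_j$ has the same class as $\Delta_{j-i}$. Identifying the third objects by a lift of $w_j$ turns the rotation into $(x,x,-\theta(w_j)x)$. This gives the second equation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
By Theorem \ref{main} (1) and Proposition \ref{length}, we only have to solve (\ref{wj}) for $n=1$. The second equation gives $w_{j-3i}=-\theta^3(w_j)$. The first, at index $j-3i$ and with $a=w_j$, then gives $w_{j+n}=-w_j$. For $n=1$ this means that $w_j=(-1)^jv^{-1}$ for a unit $v$ of degree $3i+1$. The equations (\ref{wj}) become $\theta^3(a)=(-1)^{|a|}vav^{-1}$ and $\theta(v)=(-1)^{i+1}v=(-1)^{|v|}v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comm}]
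The shift respects products of rings, so we may assume that $R$ is local and, by Proposition \ref{length}, of length two. If $D$ has a unit of odd degree, then it has characteristic $2$, and $2x=0$. So in all cases $D$ is commutative and $\theta=1$. The equations (\ref{wj}) now say that $w_j$ depends only on $j$ modulo $U$, and that $w_{j-i}=-w_j$. Given a unit of degree $3i+n$, they can be solved exactly when $-1=1$ in $D$ or $i$ has even or infinite order in $\ints/U$.
\end{proof}

For example, let $k$ be a field of characteristic other than $2$. The ring $k[v^{\pm1}][x]/(x^2)$ with $|x|=2$ is a $\Delta^2$-ring if $|v|=4$, but not if $|v|=2$.

\section{Odd primes and ring spectra}

In this last section we construct the rings of Theorem \ref{odd} and draw a consequence for ring spectra.

Consider the $\ints$-linear category with objects $P_0,P_1,P_2,P_3$, generated by arrows $a_i\colon P_0\to P_i$ and $b_i\colon P_i\to P_0$ for $i=1,2,3$. Writing $x_i=b_ia_i$, we impose the relations
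\[a_ib_i=0,\qquad x_1+x_2+x_3=0.\]
The endomorphism ring $\Pi$ of $\bigoplus P_i$ is the integral preprojective algebra of type $D_4$. Read the indices $1,2,3$ cyclically. The relations give
\[ a_ix_i=0,\qquad x_ib_i=0,\qquad x_ix_{i+1}=-x_{i+1}x_i=x_1x_2.\]
Put $\omega_0=x_1x_2$ and $\omega_i=a_ix_{i+1}b_i$. Then $\Pi$ is spanned by the four identity maps and the $24$ elements
\[ a_i,\ b_i;\qquad x_1,\ x_2,\ a_ib_j\ (i\ne j);\qquad a_ix_{i+1},\ x_{i+1}b_i;\qquad \omega_0,\ \omega_i.\]
These form a basis, since the preprojective algebra of type $D_4$ has dimension $28$ over every field. The element $\omega=\omega_0+\omega_1+\omega_2+\omega_3$ is killed by all arrows on both sides, and it is central. Define
\[ R=\Pi/(p-\omega).\]

\begin{proof}[Proof of Theorem \ref{odd}]
Multiplication by $p-\omega$ on $\Pi$ has determinant $p^{28}$, so $R$ has order $p^{28}$. The ideal generated by the arrows is nilpotent with quotient $\mathbb{F}_p^4$, so it is $J$. It is killed by $p$, and by counting it has the $24$ elements above as an $\mathbb{F}_p$-basis. On either side, the annihilator of $J$ is spanned by $\omega_0,\dots,\omega_3$. So every indecomposable projective, left or right, has simple socle isomorphic to its top, and $R$ is quasi-Frobenius \cite[\S16]{lam}.

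Identify $P_0,\dots,P_3$ with the indecomposable projective modules, and write $S_0,\dots,S_3$ for their tops. The module $P_0$ has length $10$, and the others have length $6$. For $i=1,2,3$, consider the complexes
\begin{gather*}
P_i\xrightarrow{\ \omega_i\ }P_i\xrightarrow{\ b_i\ }P_0\xrightarrow{\ a_i\ }P_i\to S_i\to0,\\
P_0\xrightarrow{\ \omega_0\ }P_0\xrightarrow{(a_j)}P_1\oplus P_2\oplus P_3\xrightarrow{(b_j)}P_0\to S_0\to0.
\end{gather*}
In each, the second map has the socle as its kernel and the third has the radical as its image. Comparing lengths shows that they are exact. Thus $\Omega^3S\cong S$ for every simple $S$, and $R$ is twisted $3$-periodic. Use these resolutions to identify $FS$ with $S$, and identify each $FP_j$ with $P_j$ compatibly with tops. By Theorem \ref{main} and Proposition \ref{finite}, $R$ is a $\Delta$-ring once we show that $\sigma$ fixes $\omega_0,\dots,\omega_3$.

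The two complexes extend to projective resolutions of period three. The one-dimensional spaces $\Ext^1(S_i,S_0)$ and $\Ext^1(S_0,S_i)$ are generated by chain maps whose first four components are, respectively,
\[ (1_{P_0},\ \mathrm{in}_i,\ x_{i+1}b_i,\ -1_{P_0})\qquad\text{and}\qquad(\mathrm{pr}_i,\ 1_{P_0},\ a_ix_{i+1},\ \mathrm{pr}_i).\]
Here $\mathrm{in}_i$ and $\mathrm{pr}_i$ are the inclusion and projection for $P_1\oplus P_2\oplus P_3$. In both cases the fourth component is the first up to sign. So $d_S[E]=\pm[E]d_{S'}$ for every extension $E\colon0\to S\to L\to S'\to0$ of simple modules. Proposition \ref{horse} and (\ref{sign}) now give $[FE]=\pm[E]$.

Let $u\colon P\to P'$ be an arrow, so that $u$ spans $\cJ(P,P')$ modulo $\cJ^2$. Choose $E$ and $\pi\colon P'\to L$, lifting $P'\to S'$, such that $\pi u$ is the projection $P\to S$. Applying $F$, we see that $(F\pi)(\sigma u)$ is the projection onto $S\subset FL$. Since $[FE]=\pm[E]$, it follows that $\sigma u\equiv\pm u$ modulo $\cJ^2$.

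Therefore $\sigma x_i\equiv c_ix_i$ modulo $\cJ^3$, with $c_i=\pm1$. The only relation among the $x_i$ modulo $\cJ^3$ is that their sum vanishes, so the $c_i$ have a common value $c$. Since $\cJ^5=0$, the map $\sigma$ multiplies each of $\omega_0,\dots,\omega_3$ by $c^2=1$. Hence $R$ is a $\Delta$-ring.

Now take any triangulation of $\cP$, and let $X=P_1$. Then $p\cdot1_X=\omega_1$ has cokernel $P_1/\soc P_1$. This module embeds in $P_0$ by $b_1$, so it contains $S_0$. By exactness it also embeds in the injective module $X/p$. Thus $P_0$ is a summand of $X/p$, and $p$ acts on $P_0$ as $\omega_0\neq0$. The last assertion follows from \cite[Propositions 1 and 5]{schwede}.
\end{proof}

Following \cite[\S4]{HL}, call a ring spectrum $E$ {\em semisimple} if every $E$-module is a retract of a coproduct of suspensions of $E$. Equivalently, its derived category satisfies the global generating hypothesis. In that case $\pi_*$ identifies the derived category with the projective $\pi_*E$-modules \cite[3.1, 4.1]{HL}. Every graded commutative $\Delta^1$-ring is the homotopy ring of a semisimple ring spectrum \cite[2.7, \S4]{HL}. Without commutativity this fails, even when $2$ is invertible.

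\begin{cor}
If $E$ is a semisimple ring spectrum, then $\pi_*E$ is twisted $3$-periodic. If $\pi_*E$ is also local, then it is one of the rings in Theorem \ref{local}. For every odd prime $p$, there is a $\Delta^1$-ring of characteristic $p^2$ that is not the homotopy ring of any semisimple ring spectrum.
\end{cor}
\begin{proof}
The first two statements follow from Theorems \ref{main} and \ref{local}. For the third, take the ring $R$ above and a triangulation of $\cP$ with suspension $\Sigma$. Let $R'$ be the graded ring with $R'_n=\Hom(\Sigma^nR,R)$. The functor $[R,-]_*$ is an equivalence from $\cP$ to the projective $R'$-modules, and it takes $\Sigma$ to the shift. So $R'$ is a $\Delta^1$-ring. If it were the homotopy ring of a semisimple ring spectrum, then $\cP$ would have a topological triangulation, contrary to Theorem \ref{odd}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{amiot} C. Amiot, {\em On the structure of triangulated categories with finitely many indecomposables}, Bull. Soc. Math. France 135 (2007), 435--474.

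\bibitem{CILLSZ} X.-W. Chen, S. O. Ivanov, J. Liu, X.-S. Lu, V. Sosnilo and C. Zhang, {\em Pretriangulated categories failing (TR4)}, arXiv:2608.09777.

\bibitem{DM1} J. D\'iaz Cabrera and F. Muro, {\em An exotic finite pretriangulated category over any algebraically closed field}, arXiv:2608.15203.

\bibitem{DM2} J. D\'iaz Cabrera and F. Muro, {\em A cohomology operation encoding the octahedral axiom}, arXiv:2610.35232.

\bibitem{dimitrova} B. Dimitrova, {\em Triangulated structures for projective modules}, arXiv:0912.4708.

\bibitem{GSS} E. L. Green, N. Snashall and \O. Solberg, {\em The Hochschild cohomology ring of a selfinjective algebra of finite representation type}, Proc. Amer. Math. Soc. 131 (2003), 3387--3393.

\bibitem{hanihara} N. Hanihara, {\em Auslander correspondence for triangulated categories}, Algebra Number Theory 14 (2020); arXiv:1805.07585.

\bibitem{HeLe} P. He and B. Le, {\em From pre-triangulation to triangulation: obstructions and exact lifting}, arXiv:2609.08684.

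\bibitem{heller} A. Heller, {\em Stable homotopy categories}, Bull. Amer. Math. Soc. 74 (1968), 28--63.

\bibitem{HL} M. Hovey and K. Lockridge, {\em Triangulations of projective modules}, arXiv:0704.3633 (our numbering refers to this text). See also {\em Semisimple ring spectra}, New York J. Math. 15 (2009), 219--243.

\bibitem{lam} T. Y. Lam, {\em Lectures on modules and rings}, Graduate Texts in Mathematics 189, Springer, 1999.

\bibitem{maclane} S. Mac Lane, {\em Homology}, Springer, 1963.

\bibitem{muro} F. Muro, {\em Enhanced finite triangulated categories}, J. Inst. Math. Jussieu 21 (2022); arXiv:1810.10068.

\bibitem{MSS} F. Muro, S. Schwede and N. Strickland, {\em Triangulated categories without models}, Invent. Math. 170 (2007), 231--241.

\bibitem{neeman} A. Neeman, {\em Triangulated categories}, Annals of Mathematics Studies 148, Princeton University Press, 2001.

\bibitem{RVdB} A. Rizzardo and M. Van den Bergh, {\em A $k$-linear triangulated category without a model}, Ann. of Math. 191 (2020), 393--437.

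\bibitem{schwede} S. Schwede, {\em Algebraic versus topological triangulated categories}, in Triangulated categories, London Math. Soc. Lecture Note Ser. 375, 2010; arXiv:0807.2592 (our numbering refers to this text).

\end{thebibliography}

\end{document}
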